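\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{per}}

\title[A tagged particle out of equilibrium]{Non--equilibrium invariance principle for a tagged particle in the exclusion process on $\Z^d$ and on the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

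\begin{abstract}
We follow a tagged particle in the symmetric simple exclusion process on the infinite cluster of Bernoulli bond percolation on $\Z^d$, with $d\ge2$ and $p\in(p_c,1]$. The particle starts at the origin, and the other particles start from a product measure with a slowly varying Lipschitz profile, bounded away from $0$ and $1$. For almost every environment, the diffusively rescaled trajectory converges to the diffusion with generator $\nabla\cdot(S(\rho)\nabla)+(S(\rho)-D)\nabla\log\rho\cdot\nabla$. Here $\partial_t\rho=D\Delta\rho$, and $S$ is the self--diffusion coefficient, which we show to be positive. For $p=1$ this is the non--equilibrium invariance principle on $\Z^d$, with no average over the choice of the particle. For a constant profile it is a quenched invariance principle on the cluster.

\medskip
\noindent\emph{Key words}: tagged particle, exclusion process, bond percolation, invariance principle, homogenization, closed forms.

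\smallskip
\noindent\emph{AMS subject classification}: 60K35, 60K37, 60F17.
\end{abstract}
\maketitle

\section{Introduction}

The motion of one particle among many others is a basic microscopic model of Brownian motion. For the symmetric exclusion process on $\Z^d$ in equilibrium, the invariance principle was proved in \cite{KV} (see also \cite{DFGW}, and \cite{Sp} for the positivity of the variance). The proof rests on the stationarity of the system seen from the particle.

Out of equilibrium much less is known. Building on the hydrodynamic limit for colored particles \cite{Q}, Rezakhanlou \cite{R} found the limiting motion of a particle \emph{chosen at random} among a macroscopic number of them (see also \cite{QRV}). Such a statement gives no information on the particle sitting at a given site. For a given particle there are results in dimension one, for exclusion \cite{JL1}, exclusion with bond disorder \cite{JL2} and zero range processes \cite{JLS}, and there is a stable limit for exclusion with long jumps \cite{J}. To our knowledge, the diffusive limit in dimension $d\ge2$ has remained open.

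We prove it here in every dimension $d\ge 2$, and we allow $\Z^d$ to be replaced by a typical realization of the supercritical percolation cluster. On the cluster the quenched invariance principle is known for a single walker \cite{SS}, \cite{BB}, \cite{MP}. For a tagged particle we know of no earlier quenched result, even in equilibrium. The interaction makes the disorder much more severe. In order to leave a dead end of length $k$, the particle must wait until all the particles in front of it have gone, which suggests a delay exponential in $k$. One should then expect traps as for conductances with a heavy tail at zero \cite{BP}, \cite{M}, where the usual heat kernel bounds can fail \cite{BBHK}.

Our starting point is the idea used by Faggionato \cite{F2} for zero range processes on the cluster. One does not ask for a Moving Particle Lemma valid for all pairs of sites. One proves a weak form of it, along a renormalized set of good sites, and discards the remaining sites by comparison with a reference measure. We apply this idea to a different object. The configuration is regarded as a part of the medium, and what is moved is the \emph{tag}, which passes from one particle to another by loops of moves that restore the configuration. The resulting Lemma \ref{mpl} gives the positivity of the self--diffusion coefficient, a Faber--Krahn inequality outside the traps, and a description of closed forms.

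A second problem is the singular initial condition. Our reference measure is the true law of the unlabelled system, with the tag on an arbitrary particle. We halve the density with respect to this measure again and again, discarding at each scale the mass that sits in traps. After a short macroscopic time the tag is spread over order $N^d$ particles, even conditionally on the whole configuration. From then on we face a linear homogenization problem.

Several tools are borrowed. Exchanges of the tag along a percolating set were used for lower bounds on self--diffusion in \cite{Sp}, \cite{BT}. We absorb random weights by the H\"older and Sobolev inequalities as in \cite{ADS}, and we use forward and backward martingales \cite{LZ} and two--scale convergence \cite{ZP}, \cite{F1}. The study of closed forms, and the average over the size of a box in Section \ref{sec:closed}, go back to Varadhan \cite{V}. For the tagged particle on $\Z^d$ compare \cite{LOV}.

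\section{Models and results}

\subsection{The environment}
Let $d\ge2$ and let $\Q$ be the law of Bernoulli bond percolation $\om$ on $\Z^d$ with parameter $p\in(p_c,1]$. Let $\cC$ be the infinite cluster and $m=\Q(0\in\cC)$. We write $x\sim y$ if $x,y\in\cC$ are joined by an open bond, and $B(x,n)$ for the ball in the graph distance of the open bonds. We set $\La_{x,n}=\{y\in\Z^d:|y-x|_\infty\le n\}$ and $\La_n=\La_{0,n}$. Translations are denoted by $\tau_x$.

By \cite[Chapters 7, 8]{G} and \cite[Theorem 1.1]{AP}, there is an integer $A$ such that, with probability at least $1-Ce^{-cn}$,
\begin{equation}\label{perc}
\begin{gathered}
\cC\cap\La_n\neq\emptyset,\qquad \cC\cap\La_{3n}\subset B(x,An)\quad\forall x\in\cC\cap\La_{3n},\\
\text{no finite cluster of diameter at least $n$ meets }\La_{3n}.
\end{gathered}
\end{equation}

Consider the translation covariant antisymmetric fields $j(x,y)$, $x\sim y$, with squared norm $\frac12\E_\Q[\sum_{y\sim0}j(0,y)^2\,|\,0\in\cC]$. Such a field is \emph{solenoidal} if $\sum_{y\sim x}j(x,y)=0$. Equivalently, it is orthogonal to all the gradients $g(\tau_y\om)-g(\tau_x\om)$. Let $\psi(x,y)\in\R^d$ be the componentwise projection of $y-x$ on the solenoidal fields. By the lattice symmetries,
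\begin{equation}\label{D}
\tfrac12\E_\Q\Big[\sum_{y\sim0}\psi(0,y)\otimes\psi(0,y)\Big|0\in\cC\Big]
=\tfrac12\E_\Q\Big[\sum_{y\sim0}\psi(0,y)\otimes y\Big|0\in\cC\Big]=D\,\mathrm{Id}.
\end{equation}
We use the following result of \cite[Section 2]{F1}. One has $D>0$. If $P^\om_t$ is the semigroup of the walk crossing each open bond at rate one, then for a.e.\ $\om$, all $t>0$ and all $f\in C_c(\R^d)$,
\begin{equation}\label{hom}
\lim_{N\to\infty}N^{-d}\sum_{x\in\cC}\big|P^\om_{N^2t}[f(\cdot/N)](x)-e^{tD\Delta}f(x/N)\big|^2=0 .
\end{equation}

\subsection{The tagged particle}
A configuration is an element $\eta\in\{0,1\}^{\cC}$, extended by zero outside $\cC$. A hole is an empty site of $\cC$. We write $\eta^{xy}$ for $\eta$ with the values at $x$ and $y$ exchanged, and $\eta^{x,i}$ for $\eta$ with the value at $x$ set to $i$.

A \emph{state} is a pair $\xi=(x,\eta)$ with $\eta_x=1$, and $X(\xi)=x$ is the position of the tag. A bond $b$ is \emph{active} if it is open and joins a particle to a hole. In this case $\xi^b$ is obtained by moving that particle across $b$, together with the tag if it carries it. Otherwise $\xi^b=\xi$. The process $\xi_t=(X_t,\eta_t)$ has generator
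\[
\cL F=\sum_b\nabla_bF,\qquad \nabla_bF(\xi)=F(\xi^b)-F(\xi).
\]

Let $\mu_\rho$ be the Bernoulli measure of density $\rho$ on $\cC$. Let $\PP_\rho$ be the joint law $\Q\otimes\mu_\rho$ of $(\om,\eta)$, conditioned on $\eta_0=1$ (hence on $0\in\cC$). It is reversible for $(\tau_{X_t}\om,\tau_{X_t}\eta_t)$. A function $g(\om,\eta)$ is \emph{local} if it depends on finitely many of the variables $\om_b$, $1_{x\in\cC}$, $\eta_x$. We regard a function $g(\om,\eta)$ as the \emph{covariant} function $g(\tau_x\om,\tau_x\eta)$ of the state.

A \emph{form} is a family $\zeta=(\zeta_b(\xi))$ which vanishes when $b$ is not active. For covariant forms we set
\[
\langle\zeta,\zeta'\rangle_\rho=\tfrac12\sum_b\E_\rho\big[\zeta_b(0,\eta)\zeta'_b(0,\eta)\big],\qquad \|\zeta\|_\rho^2=\langle\zeta,\zeta\rangle_\rho .
\]
The self--diffusion coefficient, a scalar by symmetry, is defined by
\begin{equation}\label{S}
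S(\rho)|\mathbf a|^2=\inf_{g\text{ local}}\|\mathbf a\cdot\nabla X+\nabla g\|_\rho^2,\qquad \mathbf a\in\R^d .
\end{equation}
It is upper semicontinuous and bounded by $1$.

\begin{Pro}\label{pos}
$S$ is bounded away from zero on compact subsets of $(0,1)$.
\end{Pro}

\subsection{The invariance principle}
Fix $\kappa\in(0,1/2)$ and a Lipschitz function $\rho_0:\R^d\to[\kappa,1-\kappa]$. Let $\rho(t,\cdot)=e^{tD\Delta}\rho_0$, and consider the linear equation
\begin{equation}\label{FP}
\partial_tq=\nabla\cdot\Big(S(\rho)\,\rho\,\nabla\frac q\rho+D\,\frac q\rho\,\nabla\rho\Big)
=\nabla\cdot\Big(S(\rho)\nabla q-(S(\rho)-D)\,q\,\nabla\log\rho\Big).
\end{equation}
It is uniformly parabolic, with bounded measurable coefficients. By \cite{Ar}, its Cauchy problem has a unique weak solution in $L^\infty_tL^2\cap L^2_tH^1$. The solution is given by a transition probability density which obeys Gaussian bounds and is jointly continuous when the two times are distinct. Let $Z$ be the corresponding continuous Markov process, with $Z_0=0$.

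Let $\nu_0$ be the product measure on $\{0,1\}^\cC$ with densities $\rho_0(x/N)$. If $0\in\cC$, let $\mathbf P^N_\om$ be the law of the process with $X_0=0$ and initial configuration distributed as $\nu_0$ conditioned to have a particle at the origin.

\begin{Th}\label{main}
For $\Q$--almost every $\om$ with $0\in\cC$ and every $T>0$, the process $(X_{N^2t}/N)_{t\le T}$ under $\mathbf P^N_\om$ converges in law to $Z$ in the Skorohod space $D([0,T],\R^d)$.
\end{Th}

For $p=1$ one has $D=1$, and $Z$ is the diffusion found in \cite{R} for a randomly chosen particle. For constant $\rho_0$, $Z$ is a Brownian motion with covariance $2S(\rho_0)t\,\mathrm{Id}$.

We comment on the hypotheses. The product form of $\nu_0$ and the bounds on $\rho_0$ give a finite energy property at all times. The Lipschitz condition controls the drift at mesoscopic scales. No regularity of $S$ is needed. From now on $\om$ lies in a set of full measure on which \eqref{hom} and the countably many ergodic theorems used below hold. Constants may depend on $d,p,\kappa,\rho_0$ and, in quenched estimates, on $\om$.

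\section{The law of the unlabelled particles}\label{sec:bath}

We switch off the bonds not contained in $\La_{N^3}$. This does not change the path of the tag up to time $TN^2$, with probability tending to one, because a discrepancy would have to travel along a chain of order $N^3$ successive clock rings. The part of the system that moves then has a finite state space, on which we identify measures with their weights. Sums over bonds referring to this dynamics involve only the bonds that are switched on.

Let $\nu_t$ be the law at time $t$ of the unlabelled process started from $\nu_0$. By the stirring construction, $\nu_t$ belongs to the class $\cP$ of mixtures of product measures with densities in $[\kappa,1-\kappa]$. Measures in $\cP$ have \emph{finite energy}: changing $n$ sites multiplies a weight by at most $\kappa^{-n}$. Moreover, symmetric exclusion started from a product measure is strongly Rayleigh at all times \cite[Section 5]{BBL}. We need one consequence: two occupation variables are negatively correlated under $\nu_t$, also conditionally on all the others.

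Suppose that $F>0$ and $uF$ both solve $\partial_tF=\sum_b\nabla_bF$, where $\nabla_bF=F^b-F$ and the superscripts denote composition with given involutions. Direct differentiation gives
\begin{equation}\label{convex}
\partial_t\big(F\Phi(u)\big)=\sum_b\nabla_b\big(F\Phi(u)\big)-\sum_bF^b\big[\Phi(u^b)-\Phi(u)-\Phi'(u)\nabla_bu\big].
\end{equation}

Omitting the time, set
\[
\alpha_x(\eta)=\nu\big(\eta_x=1\,\big|\,\eta_y,\ y\ne x\big)\in[\kappa,1-\kappa],\qquad a_x=\nu[\alpha_x]=\nu[\eta_x].
\]
For $b=\{x,y\}$ with $x\sim y$, set $\delta_{xy}(\eta)=\alpha_y(\eta)-\alpha_x(\eta^{xy})$. Define $\ell_{xy}$, a bounded function of the variables outside $b$, by
\[
\nu(\eta^{xy})/\nu(\eta)=\exp\{(\eta_x-\eta_y)\ell_{xy}\}.
\]
Then $\ell_{xy}$ is the difference of the values of $\log\frac\alpha{1-\alpha}$ at $\alpha_y(\eta)$ and at $\alpha_x(\eta^{xy})$. Thus $|\delta_{xy}|$ and $|\ell_b|:=|\ell_{xy}|$ are comparable.

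\begin{Le}\label{fisher}
For all $R,N\ge1$,\ \ $\int_0^{R^2}\sum_{b\subset\La_{10R}}\nu_t[\ell_b^2]\,dt\le CR^{d+2}N^{-2}$.
\end{Le}

\begin{proof}
Let a bond act on pairs $(x,\eta)$ by applying its transposition to both entries. The functions $\nu_t(\eta^{x,1})$ and $F=\nu_t(\eta^{x,0})+\nu_t(\eta^{x,1})$ solve the corresponding linear equation, and their ratio is $\alpha_x$. For a constant $c_0$ let $v_x=\nu[(\alpha_x-c_0)^2]$. Sum \eqref{convex} over $\eta$ and drop the nonpositive terms with $x\notin b$. This gives
\begin{equation}\label{v}
\partial_tv_x\le\sum_{y\sim x}(v_y-v_x)-\sum_{y\sim x}\nu[\delta_{xy}^2].
\end{equation}
With $\tilde\alpha=\alpha_x(\eta^{xy})$, a change of variables shows that, for any $\Phi$,
\begin{equation}\label{grad}
\nu[\Phi(\alpha_y)]-\nu[\Phi(\alpha_x)]=\nu\big[\Phi(\alpha_y)-\Phi(\tilde\alpha)\big]-\nu\big[\Phi(\tilde\alpha)\big(e^{(\eta_x-\eta_y)\ell_{xy}}-1\big)\big].
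\end{equation}
Take $c_0=\rho_0(0)$. By \eqref{grad}, $|v_y-v_x|\le C\nu[\ell_b^2]^{1/2}(v_x+v_y)^{1/2}$. Multiply \eqref{v} by $\phi_x=e^{-|x|/R}$ and sum by parts:
\[
\partial_t\sum_x\phi_xv_x\le CR^{-2}\sum_x\phi_xv_x-c\sum_x\phi_x\sum_{y\sim x}\nu[\ell_{xy}^2].
\]
At time zero $v_x\le C|x|^2/N^2$. Gronwall's lemma ends the proof.
\end{proof}

In the rest of this section $t$ is macroscopic, $\nu=\nu_{N^2t}$ and $\rho=\rho(t,x/N)$. A sequence $f^N(t,x,\eta)$ \emph{vanishes in the mean}, written $f^N\approx0$, if for all $B,T$
\[
\int_0^TN^{-d}\sum_{x\in\cC\cap\La_{BN}}\nu\big[|f^N|\big]\,dt\to0 .
\]
Bounds and convergence in mean square are defined in the same way. By Lemma \ref{fisher}, $N\ell_{xy}$ is bounded in mean square.

\begin{Le}\label{loceq}
$\alpha_x\approx\rho$. Consequently $\nu[\tau_xh]\approx\mu_\rho[\tau_xh]$ for every local $h$.
\end{Le}

\begin{proof}
The means $a_x$ solve the discrete heat equation. Hence $a_x\approx\rho$ by \eqref{hom}. To pass to data without compact support, use $0\le P^\om_t[\rho_0(1-f)]\le1-P^\om_tf$ for cutoffs $0\le f\le1$.

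It remains to bound $\operatorname{Var}\alpha_x=\nu[(\eta_x-a_x)\alpha_x]$. Take a set $V$ of $n$ sites in $B(x,n)\setminus\{x\}$, and put $\eps_x=\sum_{b\subset\La_{x,n}}\nu[|\ell_b|]\approx0$. For $y\in V$, the map $\eta\mapsto\eta^{xy}$ changes $\nu$ by at most $C\eps_x$ in total variation. By conditional negative correlation, $\alpha_x$ is nonincreasing in $\eta$. Therefore
\[
\operatorname{Var}\alpha_x\le C\eps_x+\frac1n\sum_{y\in V}\nu[(\eta_y-a_y)\alpha_x]+\frac1n\sum_{y\in V}\nu\big[\alpha_x(\eta^{y,0})-\alpha_x(\eta^{y,1})\big].
\]
The second term is at most $n^{-1/2}$, by negative correlation. Under a product measure with densities $\theta_y$, the last sum is the expectation of $-\alpha_x\sum_{y\in V}\frac{\eta_y-\theta_y}{\theta_y(1-\theta_y)}$, which is at most $C\sqrt n$. The same bound holds for mixtures. Let $N\to\infty$ and then $n\to\infty$.

For the last claim, in a product of distinct occupation variables replace one factor at a time by its conditional expectation.
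\end{proof}

\begin{Le}\label{strong}
For $b=\{x,y\}$ with $x\sim y$,
\[
w^N_b:=N\Big(\frac{\nu(\eta^{xy})}{\nu(\eta)}-1\Big)\ \approx\ w_b:=(\eta_x-\eta_y)\frac{\nabla\rho\cdot\psi(x,y)}{\rho(1-\rho)} .
\]
\end{Le}

\begin{proof}
The field $N(a_y-a_x)$ is bounded in mean square. Along a subsequence it has a weak two--scale limit $G(t,z)$. This is a covariant field, obtained by testing against $\varphi(t,x/N)j(x,y)$, with $\varphi\in C_c^\infty((0,\infty)\times\R^d)$ and $j$ in a countable dense family. We include in this family the components of $\psi$ and dense sets of gradients and of solenoidal fields.

Testing the discrete heat equation with $N^{-1}\varphi(t,x/N)g(\tau_x\om)$ shows that $G$ is solenoidal. For solenoidal $j$ we have $\sum_{x\sim y}[(\varphi a)_y-(\varphi a)_x]j(x,y)=0$. Since $a_x\approx\rho$, it follows that $G-\nabla\rho\cdot(y-x)$ is orthogonal to $j$. Hence $G=\nabla\rho\cdot\psi$.

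Now use \eqref{grad} with $\Phi(\alpha)=\alpha$ and $\Phi(\alpha)=\alpha^2$, multiplied by $N$. In the last term we may replace $\Phi(\tilde\alpha)$ by $\Phi(\rho)$, by Lemma \ref{loceq}, and the term then equals zero. With $c_0=0$ we obtain
\[
N(a_y-a_x)\approx\nu[N\delta_{xy}],\qquad N(v_y-v_x)\approx2\rho N(a_y-a_x).
\]
Test \eqref{v} with $\varphi\ge0$ and use \eqref{D}:
\begin{align*}
\limsup_N\int N^{-d}\sum_x\varphi\sum_{y\sim x}\nu[(N\delta_{xy})^2]\,dt
&\le m\iint\big(\rho^2\partial_t\varphi-2D\rho\nabla\rho\cdot\nabla\varphi\big)\\
&=2mD\iint\varphi|\nabla\rho|^2 .
\end{align*}
If $(N\delta_{xy})^2$ is replaced by $N\delta_{xy}G(x,y)$ or by $G(x,y)^2$, the integral on the left converges to the same number. So $N\delta_{xy}-G(x,y)\to0$ in mean square, away from $t=0$. Finally, $\delta_{xy}$ equals $\ell_{xy}$ times a factor which is bounded below and is $\approx\rho(1-\rho)$. The claim follows.
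\end{proof}

\section{A weak Moving Particle Lemma for the tag}

\begin{Le}\label{pebble}
Consider two states with the tag in $B(z,n)$, whose configurations agree outside this ball and have the same number $h\ge2n$ of holes in it. They are joined by moves inside the ball.
\end{Le}

\begin{proof}
Take a spanning tree of the ball with diameter at most $2n$, a leaf $v$, and a subtree with $h$ vertices containing $v$. Unlabelled particles on a connected graph can be rearranged at will, so we can empty the subtree. Let $x$ be the position of the tag afterwards. When $x$ is removed from the tree, the component of $v$ contains all the holes and the rest of the path from $x$ to $v$. Empty this path by moves in that component, and slide the tag to $v$. Since $v$ is a leaf, the other particles can now be brought to any prescribed positions.
\end{proof}

A site $y\in\Z^d$ is \emph{$n$--good} if $\La_{y,n}$ contains a particle and, for some $z\in\cC\cap\La_{y,n}$, the ball $B(z,An)$ contains $\cC\cap\La_{y,3n}$ and at least $2An$ holes. In this case, by Lemma \ref{pebble}, the tag can be passed between any two particles of $\La_{y,3n}$, leaving $\eta$ unchanged, by moves in $\La_{y,(A+1)n}$.

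Fix a large integer $K$. Let $\cK$ be the union of the infinite nearest--neighbor clusters of $K$--good sites. Let $\hat y$ be the site of $\cK$ closest to $y$ in $|\cdot|_\infty$, and let $\pi(y)$ be the first particle in $\La_{\hat y,K}$. All choices follow the lexicographic order. Let $W(y)\ge1$ be the least integer such that, for all $n\ge W(y)$:
\begin{itemize}
\item[(a)] $y$ is $n$--good and $\pi(y)\in\La_{y,n}$;
\item[(b)] for every neighbor $y'$ of $y$ in $\Z^d$, a path of $K$--good sites joins $\hat y$ to $\hat y'$ inside $\La_{y,n}$;
\item[(c)] $\hat y$ is the closest to $y$ among the sites of $\La_{y,n}$ joined by a $K$--good path to the complement of $\La_{y,n}$.
\end{itemize}
By (c), on $\{W(y)\le n\}$ both $\hat y$ and $\pi(y)$ coincide with local functions.

\begin{Le}\label{W}
For $K$ large, $W(0)$ has moments of all orders under $\Q\otimes\mu_\rho$, uniformly in $\rho\in[\kappa,1-\kappa]$. For a.e.\ $\om$ and all $k$,
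\begin{equation}\label{Wq}
\sup_{\nu\in\cP}\sum_{y\in\La_R}\nu[W(y)^k]\le C_k(\om)R^d\qquad\forall R\ge1 .
\end{equation}
\end{Le}

\begin{proof}
Let $(U_x)_{x\in\Z^d}$ be i.i.d.\ uniform on $[0,1]$. Any $\nu\in\cP$ can be realized so that $x\in\cC$ is occupied if $U_x<\kappa$ and empty if $U_x>1-\kappa$. We bound $W$ by a covariant function of $(\om,U)$ having all moments. The ergodic theorem then gives \eqref{Wq}.

Define \emph{surely $n$--good} like $n$--good, with two changes: only the particles and holes forced by $U$ are counted, and $\cC$ is replaced by the union of the clusters of diameter at least $n$. This event depends only on $\La_{y,(A+5)n}$. It implies that $y$ is $n$--good as soon as the ball in the definition meets $\cC$. Applying \eqref{perc} to boxes of side $n^{1/4}$, we get $|\cC\cap\La_n|\ge cn^{3/2}$ with probability at least $1-C\exp(-cn^{1/4})$. By \eqref{perc} and the Chernoff bound, a site is surely $n$--good with a probability of the same form.

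Call a site bad if it is not surely $K$--good. Split $\Z^d$ into cubes of side $K$. The events that a cube contains a bad site have a range of dependence, measured in cubes, which does not grow with $K$, and their probability tends to zero. For $K$ large, the Peierls argument gives exponential tails for the diameters of the $*$--connected clusters of bad sites.

Let $n_0\ge100$ be the least integer such that, for all $n\ge n_0$, the site $y$ is surely $n$--good, $\cC$ meets $\La_{y,n}$, and the bad clusters meeting $\La_{y,n}$ have diameter at most $n/10$. Then $n_0$ has all moments.

Fill each bad cluster by adding the finite components of its complement, and let $\cK^*$ be the complement of the filled clusters. The exterior $*$--boundary of a finite $*$--connected set is connected \cite{T}. For a maximal filled cluster it lies in $\cK^*$. Any two sites of $\cK^*$ can thus be joined without using bad sites: follow a shortest lattice path and go around the bad clusters it meets, as in \cite{AP}. If both sites are in $\La_{y,n_0}$, the new path stays in $\La_{y,2n_0}$. The balls of adjacent surely $K$--good sites intersect, so along an infinite path of such sites they lie in $\cC$. Hence $\cK^*\subset\cK$.

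The filled clusters meeting $\La_{y,n_0}$ have diameter at most $n_0/8$. So $\hat y,\hat y'\in\La_{y,n_0/4}$, and a path from $\La_{y,n_0/4}$ meets $\cK^*$ before it leaves $\La_{y,n_0}$. This proves (a), (b), (c) for $n\ge2n_0+K$.
\end{proof}

In particular, two states whose configurations differ by a finite permutation are almost surely joined by moves. A form is \emph{closed} if its sum along every loop of moves is zero. We then write $I_\zeta(\xi,\xi')$ for its sum along any path from $\xi$ to $\xi'$.

Given $\eta$, let $\Gamma(y)$ be the sum of $\zeta_b(x,\eta')^2$ over the bonds $b$ and the sites $x$ in $\La_{y,(A+1)K}$, and over the $\eta'$ with $\eta'_x=1$ that equal $\eta$ outside this box. Set
\[
Y(y)^2=\sum_{y'}\frac{\Gamma(y')}{(1+|y-y'|)^{d+1}},\qquad \cE_\nu(\zeta)=\sum_{x}\sum_b\nu\big[\eta_x\,\zeta_b(x,\eta)^2\big].
\]

\begin{Le}[Weak Moving Particle Lemma]\label{mpl}
If $\zeta$ is closed and $y,y'$ are neighbors in $\Z^d$, then
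\begin{equation}\label{mpl1}
\big|I_\zeta\big((\pi(y),\eta),(\pi(y'),\eta)\big)\big|\le CW(y)^{d+1}Y(y).
\end{equation}
Moreover $\sum_y\nu[Y(y)^2]\le C\cE_\nu(\zeta)$ for $\nu\in\cP$. If $\zeta$ is covariant and $\rho\in[\kappa,1-\kappa]$, then $\Q\otimes\mu_\rho[Y(0)^2]\le C\|\zeta\|^2_\rho$.
\end{Le}

\begin{proof}
Follow a self--avoiding path as in (b). At the step leaving a site $y''$, pass the tag from the first particle of $\La_{y'',K}$ to the first particle of the next box. This takes a bounded number of moves and restores $\eta$, so it costs at most $C\Gamma(y'')^{1/2}$. The Schwarz inequality on $\La_{y,W(y)}$ gives \eqref{mpl1}. The other two bounds follow from finite energy.
\end{proof}

The \emph{period} of a covariant closed form of finite norm is the vector
\[
\per(\zeta)_i=\Q\otimes\mu_\rho\big[I_\zeta\big((\pi(0),\eta),(\pi(e_i),\eta)\big)\big],\qquad i=1,\dots,d.
\]
Lemmas \ref{W} and \ref{mpl} give
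\begin{equation}\label{perb}
|\per(\zeta)|\le C\|\zeta\|_\rho .
\end{equation}

\begin{proof}[Proof of Proposition \ref{pos}]
By translation invariance, $\per(\mathbf a\cdot\nabla X+\nabla g)=\mathbf a$ for bounded $g$. Apply \eqref{perb}, and recall that $\kappa$ is arbitrary.
\end{proof}

\section{Spreading of the tag and tightness}

In this section time is microscopic. The measure $\bar\nu_t(x,\eta)=\nu_t(\eta)$ on states solves the forward equation of $\cL$. Let $\bar{\mathbf P}$ be the path measure started from $\bar\nu_0$; it is not normalized. If a measure evolving by $\cL$ is at most $M\bar\nu_t$ at some time $t$, then its path measure after that time is at most $M\bar{\mathbf P}$.

\begin{Pro}\label{spread}
For a.e.\ $\om$ with $0\in\cC$ and every $\delta>0$ there is $M$ such that, for all large $N$, there are a time $t_*\le\delta N^2$ and a measure $\mathbf P'\le\mathbf P^N_\om$ with the following properties:
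\begin{itemize}
\item[(i)] $\mathbf P'$ has mass at least $1-\delta$, and $\sup_{t\le t_*}|X_t|_\infty\le\delta N$ holds $\mathbf P'$--a.e.;
\item[(ii)] its marginal at time $t_*$ is at most $MN^{-d}\bar\nu_{t_*}$, and afterwards it evolves by $\cL$.
\end{itemize}
\end{Pro}

The proof needs a bound on displacements and a Faber--Krahn inequality.

\begin{Le}\label{displ}
Let $\varphi$ be $1$--Lipschitz and supported in $\La_{4R}$. Let $I\subset[0,R^2]$ be an interval, $1\le s\le|I|$ and $h>0$. Then
\[
\bar{\mathbf P}\Big(\sup_{t,t'\in I,\ |t-t'|\le s}|\varphi(X_t)-\varphi(X_{t'})|\ge h\Big)\le CR^d\Big[\frac{|I|}s\Big(\frac s{h^2}\Big)^{d+1}+\frac{sR^2}{h^2N^2}\Big].
\]
\end{Le}

\begin{proof}
The time reversal of $\bar{\mathbf P}$ is Markov, with rates $\bar\nu_t(\xi^b)/\bar\nu_t(\xi)=1+O(|\ell_b|)$. Subtract the backward Dynkin formula from the forward one. Twice an increment of $\varphi(X)$ is then the sum of an increment of a forward martingale, an increment of a backward martingale, and the time integral of a function bounded by
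\[
f_t=C\,1_{\La_{5R}}(X_t)\sum_{b\ni X_t}|\ell_b| .
\]
Both martingales have bounded jumps, occurring at rate at most $C1_{\La_{5R}}(X_t)$, and $\bar\nu_t(X\in\La_{5R})\le CR^d$. By the Burkholder--Rosenthal and Jensen inequalities, the $(2d+2)$--th moment of their oscillation on an interval of length $s$ is at most $CR^ds^{d+1}$. Covering $I$ by such intervals gives the first term.

The square of the time integral is at most $s\int_0^{R^2}f_t^2dt$. Lemma \ref{fisher} and Markov's inequality give the second term.
\end{proof}

Let $\cT_n$, the set of \emph{traps}, consist of the states $(x,\eta)$ such that $x$ is not $n$--good or $\pi(x)\notin\La_{x,n}$. On $\cT_n$ we have $W(x)>n$.

\begin{Le}\label{FK}
There is $J_0$ with the following property. Let $r\ge1$, $J\ge J_0$, $R=Jr\le N$, $1\le n\le N$ and $\nu\in\cP$. Let $0\le g\le1$ be a function of the state such that $g(\cdot,\eta)$ is supported on at most $2r^d$ sites for each $\eta$. Then
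\[
\sum_{x\in\La_R}\nu\big[\eta_x\,g^2\,1_{\cT_n^c}(x,\eta)\big]\le C\big(J^{1/2}r^2+e^{Cn^d}\big)\cE_\nu(\nabla g)+Cr^d/J .
\]
\end{Le}

\begin{proof}
Let $\gamma=4(d+2)$ and $1/\sigma=1/2+1/\gamma$. By \eqref{Wq}, the event
\[
\sum_{y\in\La_R}W(y)^{\gamma(d+1)}\le JR^d=J^{d+1}r^d
\]
fails with probability at most $C/J$. Its failure contributes at most $Cr^d/J$. On the event $W\le R$ in $\La_R$, so all the moves used below are switched on.

Set $\tilde g(y)=g(\pi(y),\eta)$ for $y\in\La_R$. At most $r^d$ sites have $W>J^{1/\gamma}$. Hence the support of $\tilde g$ has size at most $CJ^{d/\gamma}r^d$, which is less than $|\La_R|/2$ for $J\ge J_0$. We apply H\"older's inequality, the Sobolev inequality of exponent $\sigma<d$ for functions vanishing on half of a cube, and \eqref{mpl1}. With all norms taken on $\La_R$,
\begin{align*}
\|\tilde g\|_2&\le C|\operatorname{supp}\tilde g|^{\frac1d-\frac1\gamma}\|\nabla\tilde g\|_\sigma\\
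&\le CJ^{\frac1\gamma}r^{1-\frac d\gamma}\|W^{d+1}\|_\gamma\|Y\|_2\le CJ^{1/4}r\|Y\|_2 .
\end{align*}
By Lemma \ref{mpl}, $\nu[\|Y\|_2^2]\le C\cE_\nu(\nabla g)$.

Outside $\cT_n$, the states $(x,\eta)$ and $(\pi(x),\eta)$ are joined by moves in $\La_{x,(A+1)n}$. This box has at most $e^{Cn^d}$ states. By finite energy, the expected sum of $(g(x,\eta)-\tilde g(x))^2$ over such $x$ is at most $e^{Cn^d}\cE_\nu(\nabla g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
\emph{The scales.} Let $2^{\bar k}\le N^d<2^{\bar k+1}$ and fix a large integer $k_0$. For $0\le k\le\bar k-k_0$ put
\[
\begin{gathered}
j_k=\max\{k_0,\min\{k,\bar k-k\}\},\qquad J_k=j_k^8,\qquad r_k=2^{k/d},\qquad R_k=J_kr_k,\\
M_k=\kappa^{-1}2^{-k},\qquad n_k=\lceil(k+\log k_0)^{1/(d+1)}\rceil,\qquad t_{k+1}=t_k+J_kr_k^2,
\end{gathered}
\]
with $t_0=R_{-1}=0$. For $k_0$ large,
\[
R_k-R_{k-1}\ge cR_k,\qquad t_{k+1}\le CJ_kr_k^2\le R_k^2\le N^2,\qquad e^{Cn_k^d}\le C'J_k^{1/2}r_k^2 .
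\]
Here and below the constants do not depend on $k$, $k_0$ or $N$.

We construct measures $\mathbf P^N_\om=\mathbf P_0\ge\mathbf P_1\ge\cdots$. Under $\mathbf P_k$ the tag stays in $\La_{R_{k-1}}$ up to time $t_k$. After $t_k$ the measure evolves by $\cL$, and its marginal is $u_t\bar\nu_t$ with $u_t\le M_k$. This holds for $k=0$. Since the law of $\eta_t$ under $\mathbf P^N_\om$ is at most $\nu_t/\kappa$, we always have
\begin{equation}\label{fibre}
\sum_xu_t(x,\eta)\le1/\kappa\qquad\forall\eta .
\end{equation}

\emph{One step.} Let $\gamma_k$ be the $\mathbf P_k$--measure of the paths leaving $\La_{R_k}$ by time $t_{k+1}$. Lemma \ref{displ} with $\varphi(x)=(2R_k-|x|_\infty)_+$ gives
\[
\gamma_k\le CJ_k^d\big(J_k^{-d-1}+J_kr_k^2/N^2\big)\le C/J_k ,
\]
because $J_k\le(\bar k-k)^8$ and $r_k/N\le2^{-(\bar k-k)/d}$. Let $\beta_k$ be the average over $t\in[t_k,t_{k+1}]$ of $\mathbf P_k(\xi_t\in\cT_{n_k},X_t\in\La_{R_k})$.

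Put $g_t=(u_t/M_k-1/2)_+$ and $H(t)=\bar\nu_t[g_t^2]$. By \eqref{fibre}, $g_t(\cdot,\eta)$ is supported on at most $2r_k^d$ sites. By \eqref{convex}, $H'\le-\cE_{\nu_t}(\nabla g_t)$. We bound $H(t)$ by Lemma \ref{FK}, using $g_t^2\le u_t/M_k$ on the traps and outside $\La_{R_k}$. Since $H$ is nonincreasing and $H(t_k)\le2r_k^d$, averaging over $[t_k,t_{k+1}]$ gives
\[
H(t_{k+1})\le Cr_k^d\big(J_k^{-1/2}+\beta_k+\gamma_k\big).
\]
Define $\mathbf P_{k+1}$ by removing from $\mathbf P_k$ the paths counted in $\gamma_k$, and multiplying by $\min\{1,M_{k+1}/u_{t_{k+1}}(\xi_{t_{k+1}})\}$. By the Schwarz inequality, the mass lost is at most
\begin{equation}\label{loss}
\gamma_k+M_k\big(2r_k^dH(t_{k+1})\big)^{1/2}\le Cj_k^{-2}+C\beta_k^{1/2}.
\end{equation}
Note that $\sum_kj_k^{-2}\le C/k_0$.

\emph{The mass in the traps.} For $k>k_0$ we have $J_k\le k^8$. Then \eqref{Wq} with a large exponent gives
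\[
\beta_k\le M_k\sup_{\nu\in\cP}\sum_{x\in\La_{R_k}}\nu(W(x)>n_k)\le Ck^{-4}.
\]

For $k\le k_0$ the scales do not depend on $N$, once $N$ is large. On bounded time intervals the process converges locally to the process with constant density $\rho_0(0)$. By (c) and \eqref{Wq}, the set $\cT_{n_k}\cap\{X\in\La_{R_k}\}$ is approximated by local sets, uniformly in $N$ and also for the limit process. Hence $\limsup_N\beta_k\le\beta_k^{\rm eq}(\om)$, the time--averaged probability of $\cT_{n_k}$ for the limit process. Stationarity of $\PP_{\rho_0(0)}$ and Lemma \ref{W} give
\[
\E_\Q[\beta_k^{\rm eq}\,|\,0\in\cC]=\PP_{\rho_0(0)}(\cT_{n_k})\le C(k+\log k_0)^{-4}.
\]
By Fatou's lemma, $\liminf_{k_0\to\infty}\sum_{k\le k_0}(\beta_k^{\rm eq})^{1/2}=0$ for a.e.\ $\om$.

We can thus choose $k_0$ so that the losses \eqref{loss} add up to less than $\delta$ for large $N$, and so that $Ck_0^82^{-k_0/d}\le\delta$. Take $\mathbf P'=\mathbf P_{\bar k-k_0}$, $t_*=t_{\bar k-k_0}$ and $M=\kappa^{-1}2^{k_0+1}$.
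\end{proof}

\begin{Le}\label{tight}
For every Lipschitz $f$ with compact support, the processes $f(X_{N^2t}/N)$, $t\le T$, are tight, with continuous limit points.
\end{Le}

\begin{proof}
Up to a mass $\delta$ we may work under $\mathbf P'$. Before $t_*$ the oscillation is $O(\delta)$. After $t_*$ we have $\mathbf P'\le MN^{-d}\bar{\mathbf P}$. Apply Lemma \ref{displ} with $R$ a large multiple of $N$, $h$ a small multiple of $N$, and $s=\eps N^2$. The resulting bound vanishes as $\eps\to0$, uniformly in $N$.
\end{proof}

\section{Identification of the limit}

We use the following lemma, which is proved in Section \ref{sec:closed}.

\begin{Le}[Closed Forms Lemma]\label{closed}
Let $\rho\in[\kappa,1-\kappa]$ and let $\zeta$ be a covariant closed form with $\|\zeta\|_\rho<\infty$. Then $\zeta-\per(\zeta)\cdot\nabla X$ is a limit, in $\|\cdot\|_\rho$, of gradients of local functions.
\end{Le}

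\begin{Pro}\label{ident}
Let $s_N\to s\ge0$. For $t\ge s_N$ let $P^N_t$ be measures on states, of mass at most one, which evolve by $N^2\cL$ and satisfy $P^N_{s_N}\le MN^{-d}\bar\nu_{N^2s_N}$. Suppose that the law of $X/N$ under $P^N_{s_N}$ converges vaguely to $q_s(z)dz$. Then, for $t>s$, its law under $P^N_t$ converges vaguely to $q_t(z)dz$, where $q$ solves \eqref{FP}.
\end{Pro}

\begin{proof}
\emph{Step 1: compactness.} Write $\bar\nu=\bar\nu_{N^2t}$ and $P^N_t=N^{-d}u^N\bar\nu$. Then $0\le u^N\le M$, and \eqref{convex} gives
\begin{equation}\label{energy}
\int_{s_N}^TN^{-d}\cE_{\nu_{N^2t}}(N\nabla u^N)\,dt\le M .
\end{equation}
Since $\cL$ is symmetric for the counting measure,
\begin{equation}\label{weak}
\frac d{dt}P^N_t[F]=P^N_t[\partial_tF]-\frac1{2N^d}\,\bar\nu\Big[\sum_bN\nabla_bF\,\big(N\nabla_bu^N+u^N(\xi^b)\,w^N_b\big)\Big].
\end{equation}
By \eqref{energy} and Lemma \ref{fisher}, $t\mapsto P^N_t[f(X/N)]$ is equicontinuous for $f\in C_c^\infty$. Along a subsequence, the laws of $X/N$ thus converge for all $t$ to a vaguely continuous family $q_t(z)dz$ starting from $q_s$.

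We say that $v^N(t,\xi)$ has two--scale limit $v(t,z,\om,\eta)$ if
\[
\int N^{-d}\,\bar\nu\big[v^N\varphi(t,X/N)\,h\big]\,dt\to\iint\varphi\,m\rho\,\E_\rho[vh]\,dt\,dz
\]
for all $\varphi\in C_c((s,T)\times\R^d)$ and all local $h$. By Lemma \ref{loceq} and the ergodic theorem this holds for $v^N=v=1$. By the Riesz representation theorem, a sequence bounded in $L^2(N^{-d}\bar\nu\,dt)$ then has two--scale limit points, and the norm is lower semicontinuous.

Pass to a subsequence along which $u^N$ has a limit $u$ and, for each bond $b$, $N\nabla_{b+X}u^N$ has a limit $\zeta_b$. By \eqref{energy}, $\iint\|\zeta\|_\rho^2<\infty$.

\emph{Step 2: $\zeta$ is closed and $u=u(t,z)$.} The change of variables $\xi\mapsto\xi^{b+X}$ multiplies $\bar\nu$ by a factor tending to one in mean square, and it moves $X$ by at most one step. So two--scale limits commute with moves.

There are countably many sequences of moves, and the event that a given sequence forms a loop is local. As $N\nabla u^N$ is closed, so is $\zeta$ for a.e.\ $(t,z)$. As $\nabla_{b+X}u^N\to0$, the function $u$ is invariant under moves. It is then invariant under the finite permutations of $\eta$ that fix the origin. By the Hewitt--Savage law it does not depend on $\eta$. Invariance under the jumps of the tag and ergodicity of $\Q$ show that it does not depend on $\om$. In particular $q=m\rho u$.

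\emph{Step 3: $\per(\zeta)=\nabla u$.} Put $\tilde u^N(y)=u^N(\pi(y),\eta)$. For smooth $\varphi$ with compact support, summation by parts gives
\begin{multline}\label{parts}
\int N^{-d}\sum_y\varphi\,\nu\Big[I_{N\nabla u^N}\big((\pi(y),\eta),(\pi(y+e_i),\eta)\big)\Big]dt\\
=-\int N^{-d}\sum_y\partial_i\varphi\,\nu[\tilde u^N(y)]\,dt+o(1).
\end{multline}
Here we discard the events $\{W>N\}$, outside which only bonds that are switched on are needed. They are negligible by \eqref{Wq}.

Replace $\hat y$ and $\pi(y)$ by their local versions of range $n$, given by (c). Replace the path sum by zero unless the two local sites are joined by a $K$--good path in $\La_{y,n}$. By the proof of \eqref{mpl1}, the path sum changes by at most
\[
C\big(W(y)+n\big)^{d+1}\,Y(y)\,1\{W(y)\vee W(y+e_i)>n\}.
\]
By \eqref{Wq} and \eqref{energy}, the errors on both sides of \eqref{parts} vanish as $n\to\infty$, uniformly in $N$. The same estimate holds for $\zeta$. For fixed $n$, both sides pass to the two--scale limit. We obtain $\iint\varphi\per(\zeta)_i=-\iint u\,\partial_i\varphi$.

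By \eqref{perb}, $\nabla u\in L^2$. Since $q_t$ is bounded and has mass at most one, and $\nabla\rho$ is bounded, we get $q\in L^\infty_tL^2\cap L^2_tH^1$.

\emph{Step 4: the current.} Take $F=N^{-1}\varphi(t,X/N)g$ in \eqref{weak}, with $g$ local. Only finitely many bonds around the tag contribute. By Lemma \ref{strong} and the boundedness of $u^N$,
\[
\langle\zeta+uw,\nabla g\rangle_\rho=0\qquad\text{for a.e.\ }(t,z).
\]

We claim that $\langle w,\nabla g\rangle_\rho=0$. The form $w$ is covariant and $w_b(\xi^b)=-w_b(\xi)$. By reversibility of $\PP_\rho$, the pairing equals $-\E_\rho[g\sum_{b\subset\La_n}w_b]$ for large $n$. Now
\[
\sum_{b\subset\La_n}w_b=\frac1{\rho(1-\rho)}\sum_{x\in\cC\cap\La_n}(\eta_x-\rho)\sum_{y\in\La_n,\ y\sim x}\nabla\rho\cdot\psi(x,y).
\]
The terms with $x\in\La_{n-1}$ vanish because $\psi$ is solenoidal. Given $\om$, the other terms are centered and independent of $g$. This proves the claim.

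Thus $\zeta$ is orthogonal to all local gradients. By Step 3 and Lemma \ref{closed}, it is the projection of $\nabla u\cdot\nabla X$ on their orthogonal complement. By \eqref{S} and \eqref{D},
\[
\langle\zeta,\nabla X\rangle_\rho=S(\rho)\nabla u,\qquad\langle w,\nabla X\rangle_\rho=(1-\rho)\frac{D\nabla\rho}{\rho(1-\rho)}=\frac{D\nabla\rho}\rho .
\]
Finally take $F=\varphi(t,X/N)$ in \eqref{weak}. In the limit,
\[
\iint q\,\partial_t\varphi=\iint m\nabla\varphi\cdot\big(\rho S(\rho)\nabla u+Du\nabla\rho\big).
\]
This is \eqref{FP}. By uniqueness, the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<t_1<\dots<t_k$ and $f_i\in C_c(\R^d)$ with $0\le f_i\le1$. Let $\Psi(s,z)$ be the expectation of $\prod_if_i(Z_{t_i})$ for the diffusion started from $z$ at time $s<t_1$. It is continuous at $(0,0)$.

Apply Proposition \ref{spread} with $\delta<t_1$. Along a subsequence, $t_*/N^2\to s\le\delta$ and the law of $X_{t_*}/N$ under $\mathbf P'$ converges to some $q_s(z)dz$. This measure has mass at least $1-\delta$ and lives on $\{|z|_\infty\le\delta\}$. Multiplication by $f_i(X/N)$ preserves the hypotheses of Proposition \ref{ident}. Applying that proposition $k$ times, we get
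\[
\mathbf P'\Big[\prod_if_i(X_{N^2t_i}/N)\Big]\to\int q_s(z)\Psi(s,z)\,dz .
\]
Letting $\delta\to0$, we conclude that the same expectation under $\mathbf P^N_\om$ tends to $\Psi(0,0)$. So the finite dimensional distributions converge to those of $Z$.

By Lemma \ref{tight}, $f(X_{N^2\cdot}/N)$ converges in law to $f(Z)$ for every Lipschitz $f$ with compact support. The choice $f(z)=(B-|z|)_+$ shows that $\sup_{t\le T}|X_{N^2t}|/N$ is tight. Taking for $f$ the coordinates, cut off outside a large ball, we obtain the tightness of the whole process.
\end{proof}

\section{Proof of the Closed Forms Lemma}\label{sec:closed}

We may assume that $\per(\zeta)=0$. Write $I=I_\zeta$, $\mu=\mu_\rho$ and $\mu^0=\mu(\cdot\,|\,\eta_0=1)$. Let $\Omega_*$ be the event that $0\in\cC$ and all bonds of $\La_1$ are open. It has positive probability. We show that $I$ is $o(L)$ in a box of side $L$, and then we truncate it.

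\emph{Step 1: moving untagged particles.} For $\om\in\Omega_*$ and $y,z\in\cC\setminus\{0\}$, let $\Theta(y,z)$ be the $L^2(\mu^0)$ norm of $I((0,\eta),(0,\eta^{yz}))$. We claim that, a.s.\ on $\Omega_*$,
\begin{equation}\label{Delta}
\Delta_L:=L^{-d-2}\sum_{y,z\in\cC\cap\La_{4L}\setminus\{0\}}\Theta(y,z)^2\to0 .
\end{equation}

The numbers $c_b=\|\zeta_b(0,\cdot)\|_{L^2(\mu^0)}$ are a.s.\ square summable. Take a self--avoiding open path from $y$ to $z$ that avoids $0$. The transposition of $y$ and $z$ is a product of transpositions along it, each used at most twice, and these preserve $\mu^0$. Hence $\Theta(y,z)$ is at most twice the sum of $c_b$ along the path. A path through $0$ can be diverted inside $\La_1$. So, after a finite increase of the $c_b$ with $0\in b$, the bound holds for all open paths.

Fix a typical auxiliary configuration, used only to define $\pi$ and $W$. For neighbors $y,y'$, the sites $\pi(y)$ and $\pi(y')$ are joined by an open path in $\La_{y,CW(y)}$. So are $y$ and $\pi(y)$, if $y\in\cC$. As in \eqref{mpl1}, the sum of $c_b$ along these paths is at most $h(y)=CW(y)^{d+1}Y'(y)$, for some $Y'\in\ell^2(\Z^d)$.

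Join $y$ and $z$ to a uniformly chosen point of $\La_{4L}$ by lattice approximations of segments. The resulting path visits $y'$ with probability at most $C[k(y-y')+k(z-y')]$, where $k(x)=(1+|x|)^{1-d}1_{\La_{8L}}(x)$. With $h$ restricted to $\La_{4L}$, we get
\[
\Theta(y,z)\le C\big[k*h(y)+k*h(z)\big].
\]
Take $\gamma,\sigma$ as in Lemma \ref{FK}, and let $\gamma'$ be the conjugate exponent of $\gamma$. Then $\|k\|_{\gamma'}\le CL^{1-d/\gamma}$. By H\"older's inequality and the ergodic theorem, for every $n$,
\[
\|h\|_\sigma\le C_n+CL^{d/\gamma}\|Y'1_{\La_n^c}\|_2 .
\]
So $\|h\|_\sigma=o(L^{d/\gamma})$. Young's inequality gives $\|k*h\|_2=o(L)$, which proves \eqref{Delta}.

\emph{Step 2: sublinearity.} Let $2L<r\le3L$. Given $\eta$ with a particle in $\La_r$, let $\eta'$ be uniformly distributed among the rearrangements of $\eta$ in $\cC\cap\La_r$ that have $\eta'_0=1$. We claim that
\begin{equation}\label{sub}
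L^{-1}I\big((0,\eta'),(x,\eta)\big)\to0
\end{equation}
in probability under $\Q\otimes\mu$ on $\Omega_*\cap\{\eta_x=1\}$, uniformly in $r$ and in $x\in\La_L$.

Let $\hat\eta$ be $\eta$ with the values at $0$ and $\pi(0)$ exchanged. Split $I$ along
\[
(0,\eta')\to(0,\hat\eta)\to(\pi(0),\eta)\to(\pi(x),\eta)\to(x,\eta).
\]
The second and the fourth terms are finite, with laws that do not depend on $L$ or $x$. The third term is a cocycle on $\Z^d$ with stationary, integrable and centered increments. Each coordinate shift is ergodic. The $L^1$ ergodic theorem, applied along the $d$ directions in turn, shows that this term is $o(L)$ in $L^1$.

For the first term we use the Poincar\'e inequality of the Bernoulli--Laplace model \cite{DS}. For the uniform measure on the configurations of $n$ sites with a given number of particles,
\[
\operatorname{Var}F\le\frac1n\sum_{y,z}E\big[(F(\eta^{yz})-F(\eta))^2\big].
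\]
If $\hat\eta$ had law $\mu^0$, the first term would therefore have second moment at most $CL^2\Delta_L=o(L^2)$, for a.e.\ $\om\in\Omega_*$. The true law of $\hat\eta$ is absolutely continuous with respect to $\mu^0$ and does not depend on $L$. Also, $\eta$ and $\hat\eta$ have the same rearrangements once $\pi(0)\in\La_r$. This proves \eqref{sub}.

\emph{Step 3: truncation.} Fix $\eps>0$. Let $\chi$ be the projection of $\R$ on $[-\eps L,\eps L]$, and let $\theta(x)=(1-|x|_\infty/L)_+$. With $E'$ the average over $\eta'$, define
\[
G_r(\xi)=E'\big[\chi\big(I((0,\eta'),\xi)\big)\big],\qquad G(\xi)=\frac{\theta(x)}L\sum_{r=2L+1}^{3L}G_r(\xi).
\]
Let $\Omega_L=\Omega_*\cap\{\Delta_L\le\eps^2,\ |\cC\cap\La_L|\ge mL^d\}$, so that $\Q(\Omega_*\setminus\Omega_L)\to0$. We claim that
\begin{equation}\label{err}
\limsup_{L\to\infty}L^{-d}\,\E_\Q\Big[1_{\Omega_L}\sum_{x,b}\mu\big[\eta_x(\nabla_bG-\theta(x)\zeta_b)^2\big]\Big]\le C\eps^2 .
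\end{equation}
Only $x\in\La_L$ contribute. The variation of $\theta$ produces an error of size at most $\eps$ on each of the $2d$ bonds at $x$. It remains to compare the average of $\nabla_bG_r$ with $\zeta_b$.

If $b\subset\La_{2L}$, the move does not change the law of $\eta'$. Hence
\[
|\nabla_bG_r-\zeta_b|\le|\zeta_b|\,P'\big(|I((0,\eta'),\xi)|+|\zeta_b|>\eps L\big).
\]
By \eqref{sub} and the integrability of $\sum_b\zeta_b^2$, these bonds contribute $o(1)$ to \eqref{err}.

The other bonds are at distance at least $L$ from both $x$ and $0$. Under $\mu(\cdot\,|\,\eta_x=1)$, the configuration $\eta'$ has law $\mu^0$. If $b$ does not cross the boundary of $\La_r$, then
\[
|\nabla_bG_r|\le|\zeta_b(\xi)|+E'|\zeta_b(0,\eta')| .
\]
The total contribution of such terms is bounded by a tail of the series $\|\zeta\|^2_\rho$, so it is $o(1)$.

Suppose finally that $b$ joins $\La_r$ to a site $y\notin\La_r$. By the symmetry $\xi\leftrightarrow\xi^b$ we may assume that the particle is at $y$. A uniform rearrangement for $\xi^b$ is then $(\eta')^{yz}$, where $z$ is a uniformly chosen hole of $\eta'$ in $\La_r$. Thus
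\[
|\nabla_bG_r|\le|\zeta_b(\xi)|+E'\Big[2\eps L\wedge\big|I\big((0,\eta'),(0,(\eta')^{yz})\big)\big|\Big].
\]
On $\Omega_L$ there are at least $cL^d$ holes, except with probability $e^{-cL^d}$. So the last term has $L^2$ norm at most $CL^{-d}\sum_z\Theta(y,z)+CLe^{-cL^d}$. A given bond crosses the boundary for at most one $r$, and this $r$ has weight $1/L$ in $G$. By the Schwarz inequality, these terms contribute at most $C\Delta_L+o(1)\le C\eps^2+o(1)$. This proves \eqref{err}.

\emph{Step 4: averaging over translations.} Let $c_L^{-1}=\Q(\Omega_*)\sum_z\theta(z)$. Define the bounded covariant function
\[
g(\om,x,\eta)=c_L\sum_z1_{\Omega_L}(\tau_z\om)\,G(\tau_z\om,x-z,\tau_z\eta).
\]
The weight $c_L\sum_z\theta(z)1_{\Omega_L}(\tau_z\om)$ is bounded and tends to one in probability, by the ergodic theorem. The Schwarz inequality in $z$, translation invariance and \eqref{err} give
\[
\limsup_{L\to\infty}\|\nabla g-\zeta\|_\rho\le C\eps .
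\]

It remains to approximate $\nabla g$ by local gradients, for fixed $L$. Let $g_n$ be the $\PP_\rho$--conditional expectation of $g$ given $\om$ and the restriction of $\eta$ to $\La_n$. Then $g_n\to g$ in $L^2$, so $\nabla_bg_n\to\nabla_bg$ in $L^2$ for each $b$. For $b\subset\La_n\setminus\{0\}$ we have $\|\nabla_bg_n\|_2\le\|\nabla_bg\|_2$.

If $b$ joins $\La_n$ to $y\notin\La_n$, let $g_{n,y}$ be the conditional expectation given also $\eta_y$. Then $\|\nabla_bg_n\|_2\le\|\nabla_bg\|_2+2\|g_{n,y}-g_n\|_2$. By orthogonality,
\[
\sum_y\|g_{n,y}-g_n\|_2^2\le\|g-g_n\|_2^2\to0 .
\]
Hence $\|\nabla g_n-\nabla g\|_\rho\to0$.

On functions of $\om$ and of the restriction of $\eta$ to $\La_n$, the map $\nabla$ is bounded in $L^2(\PP_\rho)$, and local functions are dense among them. Since $\eps$ is arbitrary, Lemma \ref{closed} is proved. \qed

\end{document}
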